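# Explicit rigid matrices beyond the untouched-minor bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every fixed finite field we construct, in polynomial time, N×N matrices whose rank-r rigidity is Ω((N²/r) log²(N/r)). The previous bound for explicit matrices, Ω((N²/r) log(N/r)), goes back to Friedman (1993). As a consequence, an explicit linear map needs Ω(N log² N) wires in depth two. The proof rests on an expansion-or-overlap lemma for group characters, which resembles a dichotomy of Raz, Sharir and Solymosi for polynomials. The same lemma gives two-source extractors with error 2^(−δ^{O(1)}n) for entropy rates δ down to n^{−Ω(1)}.

## 1. Introduction

Logarithms are to base 2. "Explicit" means computable in deterministic polynomial time. Fix a finite field F_q of characteristic p.

The *rigidity* Rig_A(r) of a matrix A over F_q is the least number of entries that must be changed to make its rank at most r. Valiant [21] asked for explicit rigid matrices.

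### Previous results

For explicit N×N matrices, the best general bound I know of is

$$\mathrm{Rig}_A(r)=\Omega\Big(\frac{N^2}{r}\log\frac Nr\Big).\tag{1}$$

It is due to Friedman [8] and to Shokrollahi, Spielman and Stemann [19]. Such bounds are proved by finding a high-rank submatrix that the changes leave untouched. That method stops at (1), and improving (1) is a long-standing problem; see [14].

In particular, rigidity Ω(N²) was known only for r = O(log N). In that range, Alman and Liang [2] proved Rig_H(c₁ log N) ≥ (1/2 − N^{−c₂})N² for the Walsh–Hadamard matrix H. Stronger bounds are known if the construction may use an NP oracle [1, 5] or randomness [10].

### New results

**Theorem 1.** There is c = c(q) > 0 with the following property. Given integers N and R with log² N ≤ R ≤ cN, one can construct in time poly(N) an N×N zero-one matrix A such that, over F_q,

$$\mathrm{Rig}_A(r)\ \ge\ c\,\frac{N^2}{r}\log^2\frac NR\qquad\text{for all }\log^2N\le r\le R.$$

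Taking R = r improves (1) by a factor of log(N/r). Taking R = ⌊N^{0.99}⌋ gives one matrix that gains a factor of log N at all these ranks at once.

**Theorem 2.** Let p be odd, N = 2ⁿ, and H = ((−1)^{⟨u,v⟩}) with u, v ∈ F₂ⁿ. Over F_q, for every r,

$$\mathrm{Rig}_H(r)\ \ge\ N^2\Big(\frac12-4\cdot2^{-n^2/(120p^2(n+r\log q))}\Big).$$

So H has rigidity (1/2 − o(1))N² up to rank o(log² N), where [2] reaches rank c₁ log N.

**Corollary 3.** There are explicit N×N matrices for which every depth-two linear circuit over F_q has Ω(N log² N) wires.

The best previous bound over a fixed finite field was Ω(N(log N/log log N)²), by Gál, Hansen, Koucký, Pudlák and Viola [9]. Corollary 3 also exceeds the minimum size Θ(N log² N/log log N) of depth-two superconcentrators [16].

The last application concerns randomness extraction. A random variable has *min-entropy* at least k if each value has probability at most 2^{−k}. A *two-source extractor* for entropy k with error ε is a map F such that F(X,Y) is within statistical distance ε of uniform whenever X, Y are independent with min-entropy at least k.

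**Theorem 4.** There is an absolute constant C such that the following holds for all large n. If δ = k/n satisfies n^{−1/(2C)} ≤ δ ≤ 1/2, there is an explicit two-source extractor for n-bit sources of entropy k, with m = ⌊δ^C n⌋ output bits and error 2^{−m}.

Li [13] recently obtained output length Ω(n) and error 2^{−Ω(n)} for each constant δ, with an extension to slightly subconstant δ; see also Lewko [12]. As reported in [13], Doron and Goodman obtained error 2^{−k^α} for k ≥ n^{1−α}, for some constant α > 0. Theorem 4 recovers Li's parameters for constant δ. For every β > 0 it also gives error 2^{−k^{1−β}} and k^{1−β} output bits when k ≥ n^{1−α(β)}. Unlike [12, 13], it does not use the polynomial Freiman–Ruzsa theorem.

**Limitations.** Theorem 1 does not reach the rigidity needed for Valiant's lower bound on logarithmic-depth circuits, and it says nothing about infinite fields. Theorem 4 improves the error of Doron and Goodman; I do not claim a lower entropy threshold.

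### The idea

Raz, Sharir and Solymosi [18] study a polynomial that takes few values on a Cartesian product. Cauchy–Schwarz turns this into many coincidences in a family of curves. If the curves are essentially distinct, counting gives a contradiction. Otherwise they overlap with high multiplicity, and the overlap forces the variables of the polynomial to separate.

Our argument, which resembles this scheme, concerns a character with a large average on a Cartesian product. Taking a power turns the average into a random walk. The walk cannot expand at every step, so at some step many translates of its distribution overlap. This forces an approximate separation of variables (Lemma 5). Separation survives taking powers of the character, and a suitable power erases a low-rank matrix in characteristic p while preserving a Hadamard-type matrix in another characteristic.

Section 4 uses the incidence argument of [18] directly. Finding a step at which iterated sums stop growing is a familiar device, used for instance in the approximate duality argument of Ben-Sasson and Ron-Zewi [4].

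## 2. Overlap forces separation of variables

Let x and y be independent, each drawn from a finite probability space. For a complex function F(x,y) define

$$\operatorname{disc}F=\max_{|a|,|b|\le1}\big|\mathbb E\,a(x)b(y)F(x,y)\big|,$$

where a and b are complex functions. Let ‖F‖ be the infimum of Σ|c_i| over all representations F = Σ c_i a_i(x)b_i(y) with |a_i|, |b_i| ≤ 1. Directly from the definitions,

$$\|FF'\|\le\|F\|\,\|F'\|,\qquad\|\overline F\|=\|F\|,\qquad|\mathbb E\,FF'|\le\|F'\|\operatorname{disc}F.\tag{2}$$

We use Lindsey's lemma, which follows from Cauchy–Schwarz and Parseval. If e is a nondegenerate bicharacter of a finite abelian group V, and f(x), g(y) ∈ V have min-entropies at least k₁, k₂, then

$$\operatorname{disc}\,e(f(x),g(y))\le\big(|V|\,2^{-k_1-k_2}\big)^{1/2}.\tag{3}$$

For d ≥ 1, call χ a *character kernel of dimension at most d* if χ(x,y) = ξ_y(g(x)). Here g takes values in an abelian group G with |G| ≤ 2^d, and each ξ_y is a character of G.

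**Lemma 5.** Let χ be a character kernel of dimension at most d, with disc χ = ε > 0. Let ℓ ≥ 1 be an integer and put K = 2^{(d+1)/ℓ}/ε. Then there is a function M(x,y) with

$$\|M\|\le1,\qquad\|\chi M\|\le K,\qquad\mathbb E|M|\ge\frac{\varepsilon^\ell}{2\ell}.$$

*Proof.* Choose a with |a| ≤ 1 such that φ(y) = E_x a(x)χ(x,y) satisfies E|φ| = ε. By convexity, E|φ|^ℓ ≥ ε^ℓ.

Let x₁, …, x_ℓ be independent copies of x. Put S_j = g(x₁) + … + g(x_j), with S₀ = 0, and let P_j be the law of S_j. Then

$$\varphi(y)^\ell=\mathbb E\big[a(x_1)\cdots a(x_\ell)\,\xi_y(S_\ell)\big].\tag{4}$$

For 0 ≤ j < ℓ, call step j an *overlap* if P_j(S_j) ≤ K·P_{j+1}(S_{j+1}). If no step is an overlap, then P_ℓ(S_ℓ) < K^{−ℓ}. This has probability at most |G|K^{−ℓ} ≤ ε^ℓ/2.

Let E_j be the event that none of the steps 0, …, j−1 is an overlap. It depends only on x₁, …, x_j. Define

$$w_j(s)=\mathbb E\big[a(x_1)\cdots a(x_j)\,\mathbf 1_{E_j}\mathbf 1_{S_j=s}\big],$$

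$$M_j(x,y)=\sum_{s\in G}w_j(s)\,\mathbf 1\big[P_j(s)\le KP_{j+1}(s+g(x))\big]\,\xi_y(s).$$

Since |w_j| ≤ P_j, we have ‖M_j‖ ≤ 1. Substituting z = s + g(x) gives

$$\chi(x,y)M_j(x,y)=\sum_{z\in G}w_j(z-g(x))\,\mathbf 1\big[P_j(z-g(x))\le KP_{j+1}(z)\big]\,\xi_y(z).$$

The coefficient of ξ_y(z) is a function of x bounded in modulus by K·P_{j+1}(z). Hence ‖χM_j‖ ≤ K.

Now split (4) according to the first overlap. The event that it occurs at step j depends only on x₁, …, x_{j+1}. Therefore

$$\Big|\varphi(y)^\ell-\sum_{j=0}^{\ell-1}\varphi(y)^{\ell-j-1}\,\mathbb E_x\big[a(x)\chi(x,y)M_j(x,y)\big]\Big|\le\frac{\varepsilon^\ell}2.$$

As |φ| ≤ 1, averaging over y gives Σ_j E|M_j| ≥ ε^ℓ/2. One of the M_j is the required function. ∎

**Lemma 6 (power inequality).** Let χ be a character kernel of dimension at most d, and let m ≥ 1 be an integer. If disc(χ^m) ≤ 2^{−Δ} with Δ > 0, then

$$\operatorname{disc}\chi\le2\cdot2^{-\Delta^2/(30m^2d)}.$$

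*Proof.* Taking a to be the indicator of the most likely value of g(x) shows that disc(χ^m) ≥ 2^{−d}. So Δ ≤ d. For the same reason ε = disc χ is positive.

Apply Lemma 5 with ℓ = ⌈4md/Δ⌉ ≤ 5md/Δ. By convexity and (2),

$$\Big(\frac{\varepsilon^\ell}{2\ell}\Big)^{2m}\le\mathbb E|M|^{2m}=\mathbb E\Big[\chi^m\cdot(\overline{\chi M})^m M^m\Big]\le K^m2^{-\Delta}.$$

Take logarithms, and use d + 1 ≤ 2d and log(2ℓ) ≤ ℓ:

$$\Delta\le m\Big(\frac{d+1}{\ell}+(2\ell+1)\log\frac1\varepsilon+2\log(2\ell)\Big)\le\frac\Delta2+3m\ell\log\frac2\varepsilon.$$

Thus log(2/ε) ≥ Δ/(6mℓ) ≥ Δ²/(30m²d). ∎

*Remark.* The threshold d ≈ Δ² is sharp. For uniform x, y ∈ {0,1}ⁿ, let s = Σ x_j y_j and χ = i^s(−1)^{s(s−1)/2}. This is a character kernel of dimension O(n²), and χ² = H has discrepancy at most 2^{−n/2}. But χ takes only the values 1 and i, so |Eχ| ≥ 2^{−1/2}.

## 3. Rigidity

### Proof of Theorem 2

Let L have rank at most r, and let ψ be any additive character of F_q. Then χ(u,v) = H(u,v)ψ(L(u,v)) is a character kernel on G = F₂ⁿ × (row space of L), with g(u) = (u, row u of L). Its dimension is at most n + r log q.

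Since p is odd, χ^p = H. By (3), disc H ≤ 2^{−n/2}. Lemma 6 gives

$$|\mathbb E\,H\psi(L)|\le\varepsilon:=2\cdot2^{-n^2/(120p^2(n+r\log q))}.$$

Let f be the indicator of L(u,v) = 1. It is the average of ψ(L − 1) over all ψ, so |E Hf| ≤ ε. The trivial character gives |E H| ≤ ε. Wherever L = H we have 2f − 1 = H. Hence

$$\Pr[L\ne H]\ge\Pr[2f-1\ne H]=\tfrac12-\tfrac12\mathbb E\,H(2f-1)\ge\tfrac12-2\varepsilon.\qquad∎$$

### The matrix for Theorem 1

Let t = 2 if p is odd, and t = 3 if p = 2. Write e_t(z) = exp(2πiz/t). For u, v ∈ F_t^k, let h(u,v) be 1 if ⟨u,v⟩ = 0 and 0 otherwise. Define a matrix with rows and columns indexed by {1, …, s} × F_t^k:

$$A_{s,k}\big((a,u),(b,v)\big)=\mathbf 1[a\le b]\;h(u,v).$$

We regard its entries as elements of F_q. Put κ = 1/(4800p² log q).

**Proposition 7.** Let k ≥ 9600p², let N₀ = s·t^k, and let T be an integer with 1 ≤ T ≤ s/3. If L differs from A_{s,k} in at most N₀²/(1728T) entries, then rank L ≥ κk²T.

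*Proof.* Put z = ⌊s/(3T)⌋ ≥ s/(6T) and Z = z·t^k. The number of changed entries is at most TZ²/48. Choose disjoint intervals of length z in {1, …, s}, in the order

$$I_1<K_1<I_1'<I_2<K_2<I_2'<\dots<I_T'.$$

*Step 1: a random combination of rows.* Choose a_i ∈ I_i, a_i′ ∈ I_i′ and u_i ∈ F_t^k uniformly and independently, for 1 ≤ i ≤ T. Let x denote all these choices, and put

$$\rho_x=\sum_{i=1}^T\big(\text{row }(a_i,u_i)\text{ of }L-\text{row }(a_i',u_i)\text{ of }L\big).$$

The same combination of rows of A_{s,k} equals h(u_j,v) at each coordinate (b,v) with b ∈ K_j. Each row is used with probability at most 1/Z. So the two combinations differ in at most TZ/48 coordinates in expectation.

Call j *good* if u_j ≠ 0 and ρ_x(b,v) = h(u_j,v) for all but at most Z/6 of the Z pairs (b,v) ∈ K_j × F_t^k. The expected number of indices that are not good is at most T/8 + T/t^k ≤ T/4. So with probability at least 1/2, at least T/2 indices are good.

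Hence there is a fixed set J, with |J| ≥ T/2, that is the set of good indices with probability at least 2^{−T−1}.

*Step 2: a kernel with large discrepancy.* Choose an additive character ψ of F_q with ψ(1) = exp(2πi⌊p/2⌋/p). For u ≠ 0 the value ⟨u,v⟩ is uniform in F_t, so

$$\big|\mathbb E_v\,e_t(\langle u,v\rangle)\psi(h(u,v))\big|=\frac{|\psi(1)-1|}{t}\ge\frac23.$$

Changing a sixth of the terms changes such an average by at most 1/3. So for good j,

$$\big|\mathbb E_{b\in K_j,\,v}\;e_t(\langle u_j,v\rangle)\,\psi(\rho_x(b,v))\big|\ge\frac13.$$

Let y = (b_j,v_j)_{j∈J} be uniform in the product of the sets K_j × F_t^k, and define

$$\chi(x,y)=\prod_{j\in J}e_t(\langle u_j,v_j\rangle)\,\psi(\rho_x(b_j,v_j)).$$

The average over y factors over j. Therefore

$$\operatorname{disc}\chi\ge\mathbb E_x|\mathbb E_y\chi|\ge2^{-T-1}3^{-T}.\tag{5}$$

*Step 3: the power inequality.* The function χ is a character kernel on F_t^{kT} × (row space of L). Its dimension is at most d = 2kT + (rank L) log q.

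Since ψ^p = 1, we have χ^p = e_t(p Σ_{j∈J} ⟨u_j,v_j⟩). As p is invertible modulo t, (3) gives disc(χ^p) ≤ t^{−k|J|/2} ≤ 2^{−kT/4}. Lemma 6 and (5) yield

$$\frac{k^2T^2}{480p^2d}\le2+T\log6\le5T.$$

So d ≥ k²T/(2400p²). By the assumption on k, the term 2kT is at most half of this lower bound. Hence rank L ≥ κk²T. ∎

### Proof of Theorem 1

Put k = ⌊log_t(N/R)⌋ and s = ⌊N/t^k⌋. Then s ≥ R and N₀ = s·t^k ≥ N/2. If c is small enough in terms of q, then

$$k\ge9600p^2,\qquad\kappa k^2\ge6,\qquad k\ge\tfrac14\log(N/R).$$

Let A be A_{s,k}, padded with zeros to size N×N.

Given log² N ≤ r ≤ R, put T = ⌊r/(κk²)⌋ + 1. Since r ≥ k², we have T ≤ 2r/(κk²) ≤ s/3. Also κk²T > r. Proposition 7 gives

$$\mathrm{Rig}_A(r)>\frac{N_0^2}{1728\,T}\ge\frac{\kappa k^2N^2}{13824\,r}.\qquad∎$$

### Proof of Corollary 3

We use the summation argument of Pudlák [15]. Take A from Theorem 1 with R = ⌊√N⌋.

After at most doubling the number of wires, a depth-two circuit writes A as a sum of matrices of rank at most one, one for each middle gate. Let w₁ ≥ w₂ ≥ … be the numbers of wires at these gates, extended by zeros, and let W = Σ w_g. Gate g contributes a matrix with at most w_g² nonzero entries. Put z_j = 2^j w_{2^j}. By monotonicity, Σ z_j ≤ 2W.

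Deleting the gates g ≥ 2^i leaves a matrix of rank below 2^i. So whenever log² N ≤ 2^i ≤ √N,

$$\Omega\big(2^{-i}N^2\log^2N\big)\le\sum_{g\ge2^i}w_g^2\le\sum_{j\ge i}2^{-j}z_j^2.$$

Multiplying by 2^i and taking square roots gives Σ_{j≥i} 2^{(i−j)/2} z_j = Ω(N log N). Sum this over the Ω(log N) admissible values of i. The left sides total at most 4Σ z_j ≤ 8W. Hence W = Ω(N log² N). ∎

## 4. Two-source extractors

We compute a seed from the two sources, using bilinear maps in characteristic 2 and a few short hashes. The seed condenses both sources, and we finish with a product in characteristic 3. The seed depends on the sources, and Lemma 6 shows that this dependence is harmless.

Notation is reset in this section, and n, k, δ are as in Theorem 4.

### 4.1 Quoted results

An extractor F is *strong* if (X, F(X,Y)) and (Y, F(X,Y)) are within its error of (X,U) and (Y,U) respectively, where U is independent and uniform.

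* **(I) Incidences** ([7], in the form used in [22]). There is α ∈ (0, 1/2] such that for F = F_{2^r} with r prime and M ≤ |F|^{1.8}, at most M points and at most M lines in F² have O(M^{3/2−α}) incidences.
* **(B) Bourgain's extractor** ([6]; strong form in [17]). There is γ ∈ (0, 1/10) such that, for large w, there is an explicit strong extractor Bou for two 2w-bit sources of entropy (1−2γ)w, with ⌊γw⌋ output bits and error 2^{−γw}.
* **(G) Seeded extractors** [11]. There is c ∈ (0,1] such that for c^{−1} log n ≤ L ≤ n and w ≤ k/2 there is an explicit P: {0,1}ⁿ × {0,1}^L → {0,1}^w with the following property. If X has min-entropy at least k, then P(X,U) is within 2^{−cL} of uniform.

Fields of characteristic 2 or 3 can be constructed in deterministic polynomial time [20].

### 4.2 The Raz–Sharir–Solymosi argument as a condenser

Condensers of the following kind are known [3, 22]. We derive the form we need from the argument of [18].

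**Lemma 8.** There are D = δ^{−O(1)} explicit maps E₁, …, E_D: {0,1}ⁿ → F_{2^r}, with δ^{O(1)}n ≤ r ≤ n, such that the following holds. For any sets A_i of size at most 2^{0.9r}, at most 2^{k/2} strings x satisfy E_i(x) ∈ A_i for all i. The implied constants are absolute.

*Proof.* Let f(a,b) = a² + ab over F_{2^r}, with r prime. Let A, A′, A″ have size at most T, where 1 ≤ T ≤ 2^{0.9r}. We first show that

$$\#\{(a,b)\in A\times A':f(a,b)\in A''\}=O(T^{2-\alpha}).\tag{6}$$

The pairs with a = 0 contribute at most T. By Cauchy–Schwarz the others contribute at most (TQ)^{1/2}, where Q counts solutions of f(a,b) = f(a′,b′) with aa′ ≠ 0.

Put λ = a/a′. The equation says that (b,b′) lies on the line b′ = λb + a′(λ+1)². The pairs with a = a′ all give the same line and contribute at most T² solutions. The other pairs give distinct lines. So (I) gives Q = O(T^{3−2α}), which proves (6).

Now let h be least with 0.9(1−α/4)^h ≤ δ/2. Put r₀ = n, and let r_i be the least prime that is at least r_{i−1}/2. Pad a string of length r_{i−1} to a pair (a,b) of elements of F_{2^{r_i}}, and give it the three children a, b, f(a,b). After h levels we have D = 3^h maps, with r = r_h.

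Put ρ_i = 0.9(1−α/4)^{h−i} and T_i = 2^{ρ_i r_i}. If C is large, then ρ_i r_i ≥ δ^{O(1)}n tends to infinity. Also r_i = (1/2 + o(1))r_{i−1}, by the prime number theorem. So for large n, the bound (6) with T = T_i is at most T_{i−1}.

By downward induction, at most T_i values at a node of depth i send all its descendant leaves into their prescribed sets. Finally, T₀ ≤ 2^{k/2}. ∎

### 4.3 Construction

Fix an integer B with cB ≥ 3 and γB ≥ 2. Put

$$J=\lceil\log D^2\rceil,\qquad L=\lfloor\delta^{C_1}n\rfloor,\qquad L_j=B^jL,\qquad w=\lfloor k/2\rfloor.$$

Put w_j = B²L_j for j < J, and w_J = w. Since D, B^J and n/r are δ^{−O(1)}, we can fix an absolute constant C₁ such that

$$\Lambda:=12D^2B^2L_J\le\min\Big\{\frac r{10},\ \frac{\gamma w}2,\ \frac{w^2}{20000\,Dn}\Big\}.\tag{7}$$

Then take C > C₁ so large that m = ⌊δ^C n⌋ ≤ cL/4. Note that m ≥ ⌊√n⌋. Let P_j be the map from (G) with seed length L_j and output length w_j.

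Take a complete binary tree with leaves at level 0 and root at level J. It has fewer than 4D² nodes. Label the leaves by pairs (i,i′) ∈ {1, …, D}², using each pair at least once. On input (x,y), give each node of level j a seed of L_j bits, as follows.

* At a leaf (i,i′), take the first L coordinates of the field product E_i(x)E_{i′}(y).
* At a node of level j+1 whose children have seeds σ and σ′, take the first L_{j+1} bits of

$$\mathrm{Bou}\big((P_j(x,\sigma),P_j(x,\sigma')),\ (P_j(y,\sigma),P_j(y,\sigma'))\big).$$

This pairwise merging follows Rao's technique for somewhere-random sources.

Let τ be the seed at the root. Embed {0,1}^w in a field F_{3^e} with 2^w ≤ 3^e < 3·2^w. Let z ∈ F₃^{2m} be the first 2m coordinates of P_J(x,τ)·P_J(y,τ). Read z as an integer in base 3 and output it modulo 2^m.

### 4.4 The root seed is usually good

Fix independent sources X, Y of min-entropy at least k. At level j, call x *heavy for σ* if

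$$\Pr[P_j(X,\sigma)=P_j(x,\sigma)]>2^{-(1-\gamma)w_j},$$

and *light* otherwise. Define the same notions for y, using Y. A node *succeeds* if both inputs are light for its seed.

Over all seeds, the hash values of heavy inputs form a set of density at most 2^{L_j−γw_j} ≤ 2^{−L_j}. So by (G), X is heavy for an independent uniform seed with probability at most 2·2^{−cL_j}. The same holds for Y.

**Claim.** Let F be a strong extractor for entropy k′, with error η and L_j output bits. Suppose the sets 𝒜, ℬ and maps f, g satisfy, for all v,

$$\Pr[X\in\mathcal A,\ f(X)=v]\le\eta2^{-k'},\qquad\Pr[Y\in\mathcal B,\ g(Y)=v]\le\eta2^{-k'}.$$

Then the probability that X ∈ 𝒜, Y ∈ ℬ, and some input is heavy for the seed F(f(X),g(Y)) is at most 2η + 4·2^{−cL_j}.

*Proof.* This is trivial if 𝒜 or ℬ has probability below η. Otherwise condition on 𝒜 × ℬ. Then f(X) and g(Y) are independent, with min-entropy at least k′. By strongness, when testing either input for heaviness we may replace the seed by an independent uniform one, at cost η. Multiply by Pr[𝒜 × ℬ] and apply the bound for uniform seeds. ∎

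*Leaves.* Let 𝒜_i be the set of x for which the value E_i(x) has probability at most 2^{−0.9r} under X. Define ℬ_i likewise for Y. By Lemma 8, (X,Y) lies in some 𝒜_i × ℬ_{i′}, except with probability 2^{1−k/2}.

By (3), summed over the nontrivial characters, the leaf map is a strong extractor for entropy 0.8r with error 2^{L−0.3r} ≤ 2^{−0.1r}. Apply the Claim with η = 2^{−0.1r}. The probability that (X,Y) ∈ 𝒜_i × ℬ_{i′} while the leaf (i,i′) fails is at most 6·2^{−cL}.

*Internal nodes.* Consider a node of level j+1. Fix candidate values σ, σ′ for the seeds of its children, and choose one of the two. Let 𝒜 and ℬ be the sets of inputs that are light for the chosen value. The Claim applies to Bou with k′ = (1−2γ)w_j and η = 2^{−γw_j} ≤ 2^{−cL_{j+1}}.

Take a union bound over these choices. The probability that a child succeeds while the node fails is at most

$$2\cdot2^{2L_j}\cdot6\cdot2^{-cL_{j+1}}\le12\cdot2^{-L}.$$

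Altogether, the root fails with probability at most

$$\theta=2^{1-k/2}+48D^2\,2^{-cL}.$$

### 4.5 Proof of Theorem 4

The *transcript* consists of all seeds, together with the two hashes P_j(x,σ) and P_j(y,σ) at each non-root node. It has at most Λ bits.

Fix a transcript that can occur, with root seed τ. The event that it occurs is the intersection of three conditions: one on x, one on y, and the condition that the leaf seeds take their prescribed values. By Fourier expansion, the indicator of the last condition is an average of functions ±χ₂, where

$$\chi_2(x,y)=(-1)^{\sum_{i,i'}\lambda_{ii'}(E_i(x)E_{i'}(y))}$$

and the λ_{ii′} are F₂-linear functionals.

On this event, a nontrivial character of z equals

$$\chi_3(x,y)=\exp\Big(\frac{2\pi i}3\,\lambda\big(P_J(x,\tau)P_J(y,\tau)\big)\Big)$$

for a nonzero F₃-linear functional λ. The root succeeds exactly on 𝒜 × ℬ, where 𝒜 and ℬ are the sets of inputs that are light for τ.

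Suppose that 𝒜 and ℬ both have probability at least 2^{−w/10}, and condition on 𝒜 × ℬ. The two root hashes then have min-entropy at least 0.8w. The product χ = χ₂χ₃ is a character kernel on (F_{2^r})^D × F_{3^e}, of dimension at most 3Dn. Since χ² = χ₃², (3) gives

$$\operatorname{disc}(\chi^2)\le(3\cdot2^{-0.6w})^{1/2}\le2^{-w/4}.$$

By Lemma 6 and (7),

$$\operatorname{disc}\chi\le2^{1-w^2/(5760Dn)}\le2^{1-3\Lambda}.$$

So this transcript contributes at most 2^{1−3Λ} to the expectation of the character times the indicator of success. If 𝒜 or ℬ has probability below 2^{−w/10}, the same bound is trivial.

Sum over transcripts. Every nontrivial Fourier coefficient of the law of z, restricted to the success event, is at most 2^{1−2Λ} in modulus. Hence z is within θ + 9^m·2^{1−2Λ} of uniform. Reduction modulo 2^m adds at most 2^m/9^m ≤ 2^{−2m}.

We have ⌊√n⌋ ≤ m ≤ cL/4, L ≤ Λ and D² ≤ n. So the total error is at most 2^{−m} for large n. Every step of the construction runs in polynomial time. ∎
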